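\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\bG}{{\bf G}}
\newcommand{\g}{\mathfrak g}
\newcommand{\gk}{\mathfrak k}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gF}{\mathfrak F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{Optimal $L^p$ bounds for Maass forms on division algebras}
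\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\psi$ be a Hecke-Maass form, with regular spectral parameter of size $t$, on a division algebra of prime degree $n$ over a number field. We prove that $\|\psi\|_p \ll t^\epsilon \|\psi\|_2$ for a fixed $p>2$. This holds for every form when $n=2$, a case which includes compact arithmetic hyperbolic 3-manifolds, and for all but a polynomially small proportion of forms when $n \ge 3$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

Let $D$ be a central division algebra of prime degree $n$ over a number field $F$, and let $G$ be the group of elements of reduced norm one in $D \otimes_\Q \R$. Suppose that $G$ is not compact, and let $X$ be a congruence quotient of its symmetric space associated with $D$, as in Section \ref{sec2}. When $F = \Q$ this is a compact quotient of $SL_n(\R)/SO(n)$, and when $n=2$ the spaces obtained include the compact congruence hyperbolic 3-manifolds. Fix a compact set $B^*$ of regular elements of $\ga^*$, and let $\psi$ be an $L^2$-normalised Hecke-Maass form on $X$ with spectral parameter $t\lambda$, where $t \ge 2$ and $\lambda \in B^*$.

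If $m$ is the dimension of $X$ minus its rank, the local bounds of Sogge \cite{So} and Marshall \cite{Ma2} state that
\be
\label{local}
\| \psi \|_p \ll t^{\frac{m}{2}(\frac12 - \frac1p)}
\ee
for $p>2$ close to 2. This is the size of a function concentrated along a maximal flat. Marshall \cite{Ma3} used amplification to show that Hecke-Maass forms on $SL_3$ do not concentrate in this way, and asked whether a power could be saved in (\ref{local}). The expected truth, in line with the conjecture of Iwaniec and Sarnak \cite{IS} for surfaces, is that there is no power growth at all for small $p$. We prove the following.

\begin{theorem}
\label{main}
There is $p>2$, depending only on $G$, such that the bound
\be
\label{goal}
\| \psi \|_p \ll_{X, B^*, \epsilon} t^\epsilon
\ee
holds for all $\epsilon>0$ in the following cases.
\begin{enumerate}
\item[(i)] If $n=2$, it holds for every $\psi$.
\item[(ii)] For any prime $n$, it holds for all but $O(t^{\dim X - c})$ members of any orthonormal set of Hecke-Maass forms with spectral parameters in $tB^*$. Here $c = c(X)>0$, and the exceptional set does not depend on $\epsilon$.
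\end{enumerate}
\end{theorem}

If $B^*$ has interior points, the number of forms with parameter in $tB^*$ has order $t^{\dim X}$ by \cite{DKV}. In rank one regularity is no restriction, so (i) applies to all Hecke-Maass forms on a hyperbolic 3-manifold $X$. Part (ii) comes from a criterion for individual forms, in which $a(\psi,v)$ is the normalised eigenvalue of the standard Hecke operator at a finite place $v$ of norm $q_v$.

\begin{theorem}
\label{criterion}
There is $\eta>0$, depending only on $G$, such that for each $\epsilon>0$ the following holds with some $\delta>0$. If
\be
\label{thick}
\sum_{q_v \le L} |a(\psi,v)|^2 \ge L^{1-\eta}
\ee
for at least one $L$ with $(\log t)^{5/\eta} \le L \le t^\delta$, then $\| \psi \|_{2+\eta} \ll_{X,B^*,\epsilon} t^\epsilon$.
\end{theorem}

The inequality (\ref{thick}) is a weak form of the prime number theorem for $\psi \times \overline{\psi}$, and holds for every $\psi$ under the Riemann hypothesis for this $L$-function and the Ramanujan conjecture. By H\"older's inequality, (\ref{goal}) implies that
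\[
\| \psi \|_1 \gg t^{-\epsilon} \qquad \text{and} \qquad \int_E |\psi|^2 \ll t^\epsilon \, \text{vol}(E)^{1-2/p}
\]
for every measurable $E \subset X$. It therefore excludes concentration on all sets of polynomially small volume, of which tubes around flats are one example.

On the modular surface, Ki \cite{Ki} proved (\ref{goal}) with $p=4$ by means of the Fourier expansion, following a bound with a small exponent obtained from $L$-functions by Humphries and Khan \cite{HK}. Amplification has given power savings in (\ref{local}) on surfaces \cite{HH, Ma1} and on hyperbolic 3-manifolds \cite{GWX, Ho, LX, Qi}; in the latter case the best exponent for small $p$ was $\frac{9}{10}$ of the local one. We know of no earlier bound of the strength of (\ref{goal}), for any $p>2$, on hyperbolic 3-manifolds or on $SL_n$ with $n \ge 3$, even for almost all forms.

Our value of $p-2$ is very small, and we have not computed it. We are also unable to remove the exceptional set when $n \ge 3$. For $n=2$ we avoid (\ref{thick}) by using the adjoint lift, and it is possible that the lift for $GL_3$ constructed by Gan \cite{Ga} could be used in the same way. The assumptions on $D$ ensure that there are no Eisenstein series or Speh representations in the spectrum, which is essential to the argument.

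\subsection{Outline of the proof}
\label{outline}

A weighted inequality of Liu and Xi \cite{LX} allows us to replace $|\psi|^2$ by its averages on balls of radius $t^{-1/2}$. These are dominated by those of the projection $u$ of a microlocal lift $\nu$, which is a function on a homogeneous space $Y$ of $G$ that varies slowly along the diagonal subgroup $A$. Write $u_R$ for the average of $u$ at scale $1/R$. The main step, Proposition \ref{scales}, is that $\| u_R \|_{1+\eta}$ cannot be much larger than $\| u_{R^{1-\sigma}} \|_{1+\eta}$, where $\sigma>0$ is fixed. Iterating this proves the theorems.

We use an amplifier $\cT$ with non-negative coefficients such that $|\psi| \le \cT |\psi|$, but we do not insert it in a pretrace formula. Instead, the large sieve shows that $\cT$ has norm about 1 or less away from the one-dimensional representations, and is small on all but very few representations. Suppose that $\|u_R\|_{1+\eta}$ is too large, and put $f_0 = (\nu_R u_R^\eta)^{1/2}$. Positivity shows that $\langle \cT f_0, f_0 \rangle$ is at least about $\| f_0 \|_2^2$. Let $\Phi$ be the root mean square of $f_0$ on much larger balls. Because averaging over $A$ has a smoothing effect on functions on $X$, the function $\Phi$ must live on a small set, and so $\langle \cT \Phi, \Phi \rangle$ is at most about $\| f_0 \|_2^2$.

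Together these bounds say that the fine structure of $f_0$ near a point is correlated with its fine structure near the Hecke neighbours of the point. Such a correlation persists when we multiply together several translates of the fine structure, and this produces a new function $\Theta$ with $\langle \cT \Theta, \Theta \rangle$ large. A substantial part of $\Theta$ must then lie in a small number of eigenspaces of the Casimir operator. However, the frequencies of $\Theta$ are sums of independent frequencies of $f_0$, and we show in Section \ref{sec6} that the symbol of the Casimir operator is spread over many values on such sums. This is a contradiction.

The use of the inequality $|\psi| \le \cT|\psi|$ together with an $A$-invariant lift comes from work on quantum unique ergodicity \cite{BL, Li, SV}, and the comparison of fine structure at Hecke neighbours is reminiscent of Lindenstrauss' treatment of leafwise measures in \cite{Li}. That invariant measures of large dimension have regular projections was observed by Ledrappier and Lindenstrauss \cite{LL}. Applying the large sieve to a high power of a short sum is a device of Linnik, used for automorphic forms by Duke and Kowalski \cite{DK}, and the differencing in Section \ref{sec6} is similar to that of Costello, Tao, and Vu \cite{CTV}.

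\section{Notation}
\label{sec2}

We write $A \sim B$ if $A \ll B \ll A$, and use $\E$ for the average over a set of finite measure. Implied constants may depend on $X$, $B^*$, and fixed exponents, but not on $\psi$ or on the parameters $t$, $L$, and $R$. These parameters are always taken to be sufficiently large.

\subsection{Arithmetic quotients}

The algebra $D_\infty = D \otimes_\Q \R$ is a product of copies of $M_n(\R)$, $M_n(\C)$, and, if $n=2$, Hamilton's quaternions. Let $*$ be the conjugate transpose on $D_\infty$, and let $K = \{ g \in G : g g^* = 1\}$. Let $\bG$ be the quotient of the algebraic group $D^\times$ by its centre, and let $\A$ be the adeles of $F$. Fix a compact open subgroup $K_f = \prod K_v$ of $\bG(\A_f)$, and a finite set $S_f$ of finite places outside which $\bG(F_v) = PGL_n(F_v)$ and $K_v = PGL_n(\mathcal O_v)$. Sums over $v$ run over finite places outside $S_f$. Put
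\[
Y = \bG(F) \backslash \bG(\A) / K_f, \qquad X = Y/K.
\]
These spaces are compact, and we give them their natural probability measures. The group $G$ acts on $Y$ on the right with finitely many orbits, and we regard functions on $X$ as functions on $Y$.

\subsection{Lie algebras}

For $Z, W \in D_\infty$, let $(Z,W)$ be the sum over the factors of the real part of the reduced trace of $ZW$, and let $\| Z \|^2 = (Z,Z^*)$. The Lie algebra of $G$ is an orthogonal sum
\[
\g = \gk \oplus \gp = \gk \oplus \ga \oplus \gp_0,
\]
where $\gp$ consists of the Hermitian elements, $\ga$ of the diagonal ones among these, and $\gp_0$ of those with zero diagonal. We write $Z = Z_\gk + Z_\ga + Z_0$ accordingly. The form $(\, ,)$ is $\Ad(G)$-invariant and is positive definite on $\gp$, and we use it to identify $\ga^*$ with $\ga$. Let $A = \exp \ga$, and let $M$ be its centraliser in $K$. We have $\dim \gp_0 = \dim K/M = m$, and we put $d = \dim G$. Fix $H_0 \in \ga$ on which every root takes a nonzero integer value, and let $a_z = \exp( H_0 \log z)$ for $z>0$.

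Let $Z_1, \ldots, Z_d$ be the union of orthonormal bases of $\gk$ and $\gp$, acting as vector fields on $Y$. We put $\| \nabla \phi \|_2^2 = \sum \| Z_i \phi \|_2^2$, and define the Casimir operator by $\cC = -\sum (Z_i,Z_i) Z_i^2$. On $X$, this is the positive Laplacian.

\subsection{Hecke operators}

Let $T_v$ be $q_v^{-(n-1)/2}$ times the Hecke operator attached to the double coset of $\text{diag}(\varpi_v, 1, \ldots, 1)$. Its eigenvalue $a(\pi,v)$ on an automorphic representation $\pi$ is the trace of the Satake parameter. A Hecke-Maass form is a joint eigenfunction on $X$ of the invariant differential operators and of the Hecke algebras outside $S_f$.

We call a Hecke operator $\cT$ \emph{positive} if it is self-adjoint and is a combination of double cosets with non-negative coefficients. In this case $\cT 1$ is a constant, which bounds the norm of $\cT$, and
\[
\langle \cT \phi_1, \phi_2 \rangle = \iint \phi_1(y) \overline{\phi_2(x)} \, d\omega(x,y)
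\]
for a positive measure $\omega$ on $Y \times Y$ that is invariant under the diagonal action of $G$.

\subsection{Local averages}

For $g \in G$, put $[g]_R = (1 + R^2 \| g - 1 \|^2)^{1/2}$. Fix $s>2d$ so large that $\int_G [g]_R^{-s/2} dg \ll R^{-d}$, and let $\kappa_R$ be the multiple of $[g]_R^{-s}$ with integral 1, so that $\kappa_R \sim R^d [g]_R^{-s}$. If $\phi$ is a continuous function on $Y$, we define
\[
\phi_R(x) = \int_G \phi(xg) \kappa_R(g) dg, \qquad P_R \phi(x) = \E_{Z \in \g, \, \| Z \| \le 1/R} \, \phi(x \exp Z).
\]
Both operations commute with the action of $K$, and $P_R$ is self-adjoint.

\begin{lemma}
\label{kernel}
Let $\phi \ge 0$, let $R' \le R$, and fix $C>0$.
\begin{enumerate}
\item[(a)] We have $\phi_R(xg) \ll [g]_R^s \phi_R(x)$. In particular, $\phi_R(xg) \sim \phi_R(x)$ if $\| g-1 \| \ll 1/R$, and $\phi_R \ll R^d \| \phi \|_1$.
\item[(b)] The derivatives of $\phi_R$ of order $j$ are $\ll_j R^j \phi_R$.
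\item[(c)] We have $\phi_R \ll (R/R')^d \phi_{R'}$, and $P_{R'/C} \, \phi_R \ll \phi_{R'} \ll (\phi_R)_{R'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity $gh - 1 = (g-1) + (h-1) + (g-1)(h-1)$ gives $[gh]_R \ll [g]_R [h]_R$. Hence $\kappa_R(g^{-1}h) \ll [g]_R^s \kappa_R(h)$, which is (a). The invariant derivatives of $R(g-1)$ of positive order are $\ll R \|g\| \ll R[g]_R$, so those of $\kappa_R$ are $\ll R^j \kappa_R$, which is (b).

The first bound in (c) holds for the kernels. The kernel of $P_{R'/C} \phi_R$ is $\ll R'^d$ everywhere, and is $\sim \kappa_R(h) \ll \kappa_{R'}(h)$ once $R'\| h-1 \|$ exceeds a large constant. This gives the second bound. For the third, restrict the integral $\int \kappa_{R'}(hg^{-1}) \kappa_R(g) dg$ to $\| g-1 \| \le 1/R$.
\end{proof}

\section{A positive amplifier}
\label{sec3}

In this section we construct $\cT$ and describe its spectrum. Let $\gF_l(Q)$ be the set of unitary cuspidal representations of $GL_l(\A)$ with analytic conductor at most $Q$ and central character of finite order that are unramified at the finite places outside $S_f$. Theorem 1.1 of Thorner and Zaman \cite{TZ}, with the polynomial bound for the size of the family stated after it, provides $C_0 = C_0(l) \ge 1$ such that
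\be
\label{sieve}
\sum_{\Pi \in \gF_l(Q)} \Big| \sum_{N\gn \le N} \beta(\gn) a(\Pi,\gn) \Big|^2 \ll_\epsilon N^{1+\epsilon} \sum_\gn |\beta(\gn)|^2 \qquad \text{for } N \ge Q^{C_0}.
\ee
Here $\gn$ runs over ideals prime to $S_f$, and the $a(\Pi,\gn)$ are the coefficients of the standard $L$-function. Put $\vartheta = 1/(n^2+6)$. For $l \le \max(n,3)$, the bound of Luo, Rudnick, and Sarnak \cite{LRS} gives $|a(\Pi,v)| \le l q_v^{1/2 - \vartheta}$.

\begin{lemma}
\label{few}
Let $2 \le l \le \max(n,3)$, $0 < \eta \le \vartheta/4$, and $-\eta \le b \le \vartheta/4$. Suppose that $(\log Q)^{4/\eta} \le L \le Q$ and $\sum_{q_v \le L} |\beta_v|^2 \le L^{\eta-1}$. Then the number of $\Pi \in \gF_l(Q)$ with
\[
\Big| \sum_{q_v \le L} \beta_v a(\Pi,v) \Big| \ge L^{-b}
\]
is less than $Q^{2(C_0+1)(\eta+b)}$. In particular, there are none if $b = -\eta$.
\end{lemma}

\begin{proof}
Let $j$ be the least integer with $L^j \ge Q^{C_0}$, so that $j \le \log Q \le L^{\eta/4}$. Given $\Pi$ as in the statement, put $z_v = \beta_v a(\Pi,v)$, and let $p_i$ and $e_i$ be the power sums and elementary symmetric functions of the $z_v$. We have $\| z \|_2 \le l L^{\eta/2 - \vartheta}$, and so $j \| z \|_2 \le |p_1|/2$. Now
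\[
j! \, e_j = \sum_{\sigma \in S_j} \text{sgn}(\sigma) \prod_{\text{cycles } c \text{ of } \sigma} p_{|c|}.
\]
At most $j^i$ permutations move exactly $i$ points, and each of these contributes at most $|p_1|^{j-i} \| z \|_2^i$. It follows that $j! |e_j| \ge |p_1|^j/2 \ge L^{-bj}/2$.

On the other hand, $e_j$ is a sum as in (\ref{sieve}), with $N = L^j$ and $\sum |\beta(\gn)|^2 \le L^{(\eta-1)j}/j!$. Taking $\epsilon = \eta/4$, we find that the number of $\Pi$ is
\[
\ll j! \, L^{j(5\eta/4 + 2b)} \le L^{j(3\eta/2 + 2b)}.
\]
It is therefore less than $L^{2j(\eta+b)}$, and we have $L^j \le Q^{C_0+1}$.
\end{proof}

For a finite set $\cE \subset \R$, let $\Pi_\cE$ be the orthogonal projection of $L^2(Y)$ onto the sum of the eigenspaces of $\cC$ with eigenvalue in $\cE$.

\begin{prop}
\label{amplifier}
There is $C_1 = C_1(G)$ with the following property. Let $0 < \eta \le b \le \vartheta/4$ and $L \ge (\log t)^{5/\eta}$, and suppose that $n=2$ or that (\ref{thick}) holds. Then there is a positive Hecke operator $\cT$, with $\cT 1 \le L^n$, such that
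\be
\label{sub}
|\Psi| \le \cT |\Psi|
\ee
for every function $\Psi$ on $Y$ with the same Hecke eigenvalues as $\psi$. Moreover, for each $L \le R \le t$ there is a set $\cE \subset \R$ with $|\cE| \le R^{C_1 b}$ such that all $\phi \in C^\infty(Y)$ satisfy
\begin{align}
\label{spec1}
\langle \cT \phi, \phi \rangle & \le 2L^\eta \| \phi \|_2^2 + O( L^n \| \phi \|_1^2) + L^n R^{-4} \| \nabla \phi \|_2^2, \\
\label{spec2}
\langle \cT \phi, \phi \rangle & \le 2L^{-b} \| \phi \|_2^2 + L^n \| \Pi_\cE \phi \|_2^2 + L^n R^{-4} \| \nabla \phi \|_2^2.
\end{align}
\end{prop}

\begin{proof}
Suppose first that (\ref{thick}) holds, and let $\Sigma$ be its left hand side. We take
\[
\cT = \frac12 \sum_{q_v \le L} \beta_v (T_v + T_v^*), \qquad \beta_v = |a(\psi,v)| / \Sigma.
\]
Then $\sum \beta_v^2 \le L^{\eta-1}$, and (\ref{sub}) follows from $\sum \beta_v |a(\psi,v)| = 1$. As $T_v 1 \le 2q_v^{(n-1)/2}$, we also have $\cT 1 \le L^n$.

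Decompose $L^2(Y)$ as the orthogonal sum of the spaces $\pi^{K_f}$, where $\pi$ runs over automorphic representations of $\bG(\A)$. Both $\cT$ and $\cC$ act on each summand by scalars. Call $\pi$ \emph{low} if its summand contains a smooth $\phi \ne 0$ with $\| \nabla \phi \|_2 \le R^2 \| \phi \|_2$. The representations that are not low are accounted for by the last terms of (\ref{spec1}) and (\ref{spec2}). There are finitely many one-dimensional $\pi$. They are spanned by functions of modulus one, and so give the middle term of (\ref{spec1}).

Let $\pi$ be low and not one-dimensional. As $n$ is prime, its Jacquet-Langlands transfer to $GL_n$ is cuspidal \cite{BR, MW}. The transfer has the same infinitesimal character as $\pi$, and the same Satake parameters outside $S_f$. Its finite conductor is bounded in terms of $K_f$. The summand contains an eigenfunction of the elliptic operator $-\sum Z_i^2$ with eigenvalue at most $R^4$, so the infinitesimal character is $O(R^2)$ by elliptic regularity. The transfer therefore lies in $\gF_n(Q)$, where $Q = R^C$ and $C$ depends only on $G$. By Lemma \ref{few}, the eigenvalue of $\cT$ on $\pi$ is at most $L^\eta$, and is at most $L^{-b}$ unless the transfer is one of $R^{O(b)}$ representations. We let $\cE$ consist of 0 and the Casimir eigenvalues of these exceptions.

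Now let $n=2$. Let $\Xi$ be the finite group of Hecke characters of order at most two that are unramified at the finite places outside $S_f$. Sort the places with $q_v \le L$ into $|\Xi|$ classes according to the values of these characters. Each class has $\gg L/\log L$ elements, and we distribute a weight $1/|\Xi|$ evenly over it. The resulting weights satisfy
\be
\label{balance}
\sum \beta_v = 1, \qquad \sum \beta_v^2 \le L^{\eta-1}, \qquad \sum \beta_v \chi(v) = 0 \quad \text{for } 1 \ne \chi \in \Xi.
\ee
We take $\cT = \sum \beta_v (T_v + T_v^2 - 1)$. The operator $T_v^2-1$ is positive, and $|a| + |a^2-1| \ge 1$ for all $a$, which gives (\ref{sub}). Clearly $\cT 1 \le L^2$.

The sum $\sum \beta_v T_v$ is treated as before. The eigenvalue of $T_v^2-1$ on $\pi$ is the coefficient at $v$ of the adjoint lift of its transfer. By Gelbart and Jacquet \cite{GJ}, this lift is compatible with the local correspondences, and is either cuspidal on $GL_3$, or the sum of a nontrivial element of $\Xi$ and a cuspidal representation of $GL_2$, or the sum of three nontrivial elements of $\Xi$. The characters contribute nothing by (\ref{balance}), and we apply Lemma \ref{few} to the remaining constituent if there is one. If the infinitesimal character of $\pi$ at an embedding of $F$ is $\{ \pm \mu \}$, then that of this constituent is $\{ \pm 2\mu, 0 \}$ or $\{ \pm 2\mu \}$. Each exceptional constituent thus determines the Casimir eigenvalue of $\pi$, and we add these values to $\cE$.
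\end{proof}

\section{Reduction to local averages}
\label{sec4}

We first construct a microlocal lift of $\psi$ at scale $t^{-1/2}$. This is the only place where we use the regularity of $\lambda$.

\begin{prop}
\label{lift}
There is a continuous function $\nu \ge 1$ on $Y$ with $\| \nu \|_1 \ll 1$ and the following properties, where $u(x) = \int_K \nu(xk) dk$.
\begin{enumerate}
\item[(a)] We have $\nu_R(xa) \sim \nu_R(x)$ for all $R$, and for $a$ in any fixed compact subset of $A$.
\item[(b)] If $\cT$ is positive and satisfies (\ref{sub}), then $\nu_R^{1/2} \le \cT \nu_R^{1/2}$ for all $R$.
\item[(c)] We have $P_{\sqrt t} |\psi|^2 \ll u_{\sqrt t}$.
\end{enumerate}
\end{prop}

\begin{proof}
Write the Iwasawa decomposition as $g \in N \exp(A(g)) K$, and let $\pi$ be the spherical principal series of $G$ with parameter $t\lambda$, realised on $L^2(M \backslash K)$. It is unitary and irreducible \cite{Ko}, so there is a $G$-equivariant isometry $\iota : L^2(M \backslash K) \to L^2(Y)$ with $\iota(1) = \psi$. All functions in its image have the Hecke eigenvalues of $\psi$. For $Z \in \g$, the operator $\pi(Z)$ is multiplication by $it(\lambda, \Ad(k) Z)$ plus a first order differential operator that is independent of $t\lambda$.

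Call a function on $M \backslash K$ a \emph{bump} if it is supported within $O(t^{-1/2})$ of the identity coset and its derivatives of order $j$ are $\ll_j t^{m/4 + j/2}$. Bumps have bounded $L^2$ norm, and are preserved by the operators
\[
\delta_Z = t^{-1/2} \big( \pi(Z) - it(\lambda,Z) \big).
\]
Choose a bump $\phi \ge 0$ with integral $\sim t^{-m/4}$, supported within $c t^{-1/2}$ of the identity coset for a small constant $c$. Put $\Psi = \iota(\phi)$, and define
\[
\mu = \sum_{j=0}^{m+1} \sum_{i_1, \ldots, i_j} |\iota( \delta_{Z_{i_1}} \cdots \delta_{Z_{i_j}} \phi)|^2, \qquad \nu(x) = 1 + \int_\ga \mu(x \exp H) e^{-\|H\|} dH.
\]
Then $\| \nu \|_1 \ll 1$. For bounded $a \in A$ we have $\nu(xa) \sim \nu(x)$ and $\kappa_R(aga^{-1}) \sim \kappa_R(g)$, which give (a).

The class of functions $h \ge 0$ with $h^{1/2} \le \cT h^{1/2}$ is invariant under $G$, and is closed under sums and integrals by Minkowski's inequality. It contains the terms of $\mu$ by (\ref{sub}). It also contains 1, as integrating (\ref{sub}) shows that $\cT 1 \ge 1$. This proves (b).

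To prove (c), let $a = \exp H$ with $\| H \| \le 1$. Projecting $\pi(a)\phi$ to the $K$-fixed line gives
\[
\int_K \Psi(xka) dk = c_a \psi(x), \qquad c_a = \int_K \phi(k) e^{(\rho - it\lambda)(A(ka^{-1}))} dk,
\]
where $\rho$ is half the sum of the positive roots. As $\Ad(a)\gk$ is orthogonal to $\ga$, the map $k \mapsto A(ka^{-1})$ has vanishing derivative at the identity. The phase thus varies by $O(c^2)$ on the support of $\phi$, and $|c_a| \sim t^{-m/4}$. Fix $x$, and for $W \in \g$ with $\| W \| \le 2$ write
\[
\Psi(x \exp(t^{-1/2}W) ka) = e^{it^{1/2}(\Ad(k)\lambda, W)} h_k(W).
\]
Differentiating the left hand side in a direction $W'$ amounts to applying $t^{-1/2}\pi(Z)$ to $\phi$, where $Z = \Ad(ka)^{-1}(W' + t^{-1/2}E(W))$ and $E(W) \in \g$ has bounded derivatives. Differentiating $h_k$ therefore amounts to applying $\delta_Z + i(\Ad(k)\lambda, E(W))$. By induction, the Sobolev norm of $h_k$ on the ball satisfies
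\[
\| h_k \|_{H^{m+1}}^2 \ll \int_{\|W\| \le 2} \mu(x \exp(t^{-1/2}W) ka) dW.
\]
We insert a smooth cutoff in $W$, expand the square, and integrate by parts $m+1$ times to obtain
\[
P_{\sqrt t} |\psi|^2(x) \ll t^{m/2} \iint_K \frac{ \| h_k \|_{H^{m+1}} \| h_{k'} \|_{H^{m+1}} }{ (1 + t^{1/2} \| \Ad(k)\lambda - \Ad(k')\lambda \|)^{m+1} } dk dk' \ll \int_K \| h_k \|_{H^{m+1}}^2 dk.
\]
The last step is Schur's test, and uses the fact that $kM \mapsto \Ad(k)\lambda$ is an embedding of the $m$-dimensional manifold $K/M$, uniformly for $\lambda \in B^*$. Averaging over $H$ gives (c).
\end{proof}

The next proposition is the main step in the paper, and will be proven in Section \ref{sec5}.

\begin{prop}
\label{scales}
There are $0 < \eta < 1/d$, $0<\sigma<1$, and $C_2 \ge 1$, depending only on $G$, with the following property. Let $L \ge (\log t)^{5/\eta}$, and suppose that $n=2$ or that (\ref{thick}) holds. Then
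\[
\| u_R \|_{1+\eta} \le L^{C_2} \| u_{R^{1-\sigma}} \|_{1+\eta} \qquad \text{for } L^{C_2} \le R \le t.
\]
\end{prop}

To pass below the scale $t^{-1/2}$ we use Proposition 2.1 of Liu and Xi \cite{LX}, which is a variable coefficient form of an inequality of Carbery, Iliopoulou, and Wang \cite{CIW}. For eigenfunctions it reads as follows. Let $\varphi$ be an $L^2$-normalised Laplace eigenfunction with eigenvalue $\Lambda^2 \ge 1$ on a compact Riemannian manifold of dimension $e \ge 3$. Then for any weight $h \ge 0$,
\be
\label{weighted}
\int |\varphi|^2 h^{2/(e+1)} \ll_\epsilon \Lambda^\epsilon \sup_T \Big( \Lambda^{(e-1)/2} \int_T h \Big)^{2/(e+1)},
\ee
where $T$ runs over the $\Lambda^{-1/2}$-neighbourhoods of geodesic segments of length one.

\begin{proof}[Proof of Theorems \ref{criterion} and \ref{main}(i)]
Take $L$ as in Theorem \ref{criterion}, or $L = (\log t)^{5/\eta}$ in the case of Theorem \ref{main}(i), and write $L = t^y$ with $y \le \delta$. Starting from $R = \sqrt t$, we apply Proposition \ref{scales} until $R < L^{C_2}$, and then use the bound $u_R \ll R^d$. This takes $O(\log(1/y))$ steps, so the function $U = u_{\sqrt t}$ satisfies
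\[
\| U \|_{1+\eta} \ll t^{O(y \log (1/y))} \le t^\epsilon
\]
if $\delta$ is small enough. As $U$ varies by a bounded factor on balls of radius $O(t^{-1/2})$, Proposition \ref{lift}(c) gives
\be
\label{half1}
\int_X |\psi|^2 U^\eta \ll \int_X U^{1+\eta} \ll t^{2\epsilon}.
\ee
It also shows that $h = |\psi|^2/U$ has bounded average on every ball of radius $t^{-1/2}$, and hence on every tube $T$. We may apply (\ref{weighted}) after passing to a finite cover of $X$ that is a manifold, and multiplying by a circle if $\dim X = 2$. Since $\eta \le 2/(e+1)$, this and H\"older's inequality give
\be
\label{half2}
\int_X |\psi|^2 ( |\psi|^2/U)^\eta \ll t^\epsilon.
\ee
By Cauchy-Schwarz, (\ref{half1}) and (\ref{half2}) imply that $\int |\psi|^{2+\eta} \ll t^{2\epsilon}$.
\end{proof}

\section{Comparison of scales}
\label{sec5}

We now prove Proposition \ref{scales}. Put $r = d+1$. For $z_1, \ldots, z_r \in [1,2]$ and $\xi_1, \ldots, \xi_r \in \gp_0$, define
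\[
\cQ(z,\xi) = (\zeta,\zeta), \qquad \text{where} \quad \zeta = \sum_{i=1}^r \Ad(a_{z_i}) \xi_i.
\]
We shall need to know that $\cQ$ does not concentrate near a small set of values. The following statement will be proven in Section \ref{sec6}.

\begin{prop}
\label{anti}
There is $0 < c_1 < 1$, depending only on $G$, such that the following holds for all sufficiently small $\delta>0$. Let $h \ge 0$ be a function on $[1,2] \times \gp_0$, supported in $\| \xi \| \le 1$, with $\iint h \le 1$ and $\int h(z,\xi) d\xi \le \delta^{-c_1}$ for all $z$. Put
\[
\gamma = \int_1^2 \sup_{\xi'} \int_{\| \xi - \xi' \| \le \delta^{c_1}} h(z,\xi) d\xi \, dz.
\]
If $\cE \subset \R$ has at most $\delta^{-c_1}$ elements, then
\[
\int_{\dist(\cQ(z,\xi), \cE) \le \delta} \, \prod_{i=1}^r h(z_i,\xi_i) dz_i d\xi_i \le (r\gamma + \delta^{c_1})^{2^{-r}}.
\]
\end{prop}

We choose constants in the following order:
\[
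\theta = \frac{1}{4d}, \qquad \sigma = \frac{c_1 \theta}{10}, \qquad b = \min\Big( \frac{\sigma}{C_1}, \frac{\vartheta}{4} \Big), \qquad \eta = \min \Big( \frac{\sigma}{d}, \frac{b}{2r(n+1)} \Big).
\]
Let $\cT$ and $\cE$ be given by Proposition \ref{amplifier}, so that $|\cE| \le R^\sigma$. Put $R_0 = R^{1-\sigma}$ and $R_1 = R^{1-\theta}$, and note that $R_1 < R_0 < R = o(R_1^2)$. Define
\[
w = u_R^\eta, \qquad f_0 = (\nu_R w)^{1/2}, \qquad I = \| f_0 \|_2^2 = \int u_R^{1+\eta}, \qquad \tau = \frac{\| u_{R_0} \|_{1+\eta}}{\| u_R \|_{1+\eta}} + R^{-\sigma}.
\]
The function $w$ is $K$-invariant and satisfies $1 \le w \ll R^\sigma$. We have $I \ge 1$, and H\"older's inequality gives
\be
\label{holder}
\int \nu_{R_0} w = \int u_{R_0} w \le \tau I.
\ee
It suffices to prove that
\be
\label{taubound}
\tau \gg L^{-(n+1)2^r},
\ee
as the term $R^{-\sigma}$ is negligible in comparison when $R \ge L^{C_2}$ and $C_2$ is large. We may therefore assume from now on that $\tau \le L^{-n}$.

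\subsection{Two bounds for Hecke correlations}

\begin{lemma}
\label{lower}
We have $\langle \cT f_0, f_0 \rangle \gg L^{-n\eta} I$.
\end{lemma}

\begin{proof}
Proposition \ref{lift}(b) gives
\[
I \le \iint \nu_R(x)^{1/2} \nu_R(y)^{1/2} w(x) d\omega(x,y).
\]
Let $E$ be the set of pairs with $u_R(y) < u_R(x)/4L^{2n}$. It is invariant under the diagonal action of $K$. Averaging over $K$ and applying Cauchy-Schwarz, we see that its contribution is at most
\[
\iint_E u_R(x)^{1/2} u_R(y)^{1/2} w(x) d\omega \le \frac{\cT 1}{2L^n} I \le I/2.
\]
Outside $E$ we have $w(x) \ll L^{n\eta} w(x)^{1/2} w(y)^{1/2}$, and the lemma follows.
\end{proof}

Fix an even function $b_0 \in C_0^\infty(\ga)$ that is non-negative and has integral 1, and put $\cA \phi(x) = \int_\ga \phi(x \exp H) b_0(H) dH$.

\begin{lemma}
\label{smoothing}
If $\phi \in L^2(X)$, then $\| \cA (1 - P_{R_0}) \phi \|_{L^2(Y)} \ll R_0^{-1/3} \| \phi \|_2$.
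\end{lemma}

\begin{proof}
Both $P_{R_0}$ and the compression of $\cA^2$ to $L^2(X)$ are diagonal in an orthonormal basis of joint eigenfunctions of the invariant differential operators. We may thus assume that $\phi$ is a member of such a basis, with Laplace eigenvalue $\Lambda^2$ and spherical function $\varphi$. Then $1 - P_{R_0}$ acts on $\phi$ by a scalar of size at most $\min(2, \Lambda/R_0)$, and
\[
\| \cA \phi \|_2^2 = \int_\ga (b_0 * b_0)(H) \varphi(\exp H) dH.
\]
As $|\varphi| \le 1$, smoothly removing the $\epsilon$-neighbourhood of the root hyperplanes changes this integral by $O(\epsilon)$. On the remaining set, $\varphi(\exp H)$ is an eigenfunction of the radial part of the Laplacian, which is the Euclidean Laplacian plus a vector field with coefficients $O(\epsilon^{-1})$ and divergence $O(\epsilon^{-2})$. Integrating by parts bounds the remaining integral by $O(\epsilon^{-2} \Lambda^{-2})$. Hence $\| \cA \phi \|_2 \ll (1+\Lambda)^{-1/3}$, which gives the result.
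\end{proof}

We define the envelope $\Phi > 0$ of $f_0$ by
\[
\Phi(x)^2 = \int_1^2 (\nu_R w)_{R_1}(x a_z) dz.
\]
We have $\| \Phi \|_2^2 = I$. By Lemma \ref{kernel} and Proposition \ref{lift}(a), the derivatives of $\Phi$ of order $j$ are $\ll R_1^j \Phi$, and $\Phi^2 \gg \nu_{R_1}$.

\begin{lemma}
\label{upper}
We have $\langle \cT \Phi, \Phi \rangle \ll L^\eta I$.
\end{lemma}

\begin{proof}
By (\ref{spec1}) and our assumption that $\tau \le L^{-n}$, it suffices to show that $\| \Phi \|_1^2 \ll \tau I$. Put $\phi = \nu_R \nu_{R_1}^{-1/2}$. Applying in turn Cauchy-Schwarz, Proposition \ref{lift}(a), and Lemma \ref{kernel}(a), we obtain
\[
\| \Phi \|_1^2 \ll \int \Phi^2 \nu_{R_1}^{-1/2} \ll \int (\nu_R w)_{R_1} \nu_{R_1}^{-1/2} \ll \int_G [g]_{R_1}^{s/2} \kappa_{R_1}(g) dg \int \phi w \ll \int \phi w.
\]
We have $\cA \phi \sim \phi \le \nu_R$. Lemma \ref{kernel}(c) also gives $\phi^2 \ll R^{\theta d} \nu_R$, so that $\| \phi \|_2 \ll R^{1/8}$. Therefore
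\begin{align*}
\int \phi w & \ll \int (\cA \phi) P_{R_0} w + \int \phi \, \cA(1 - P_{R_0}) w \\
& \ll \int (P_{R_0} \nu_R) w + R^{1/8} R_0^{-1/3} R^\sigma
\end{align*}
by Lemma \ref{smoothing}. The first term is $\ll \tau I$ by Lemma \ref{kernel}(c) and (\ref{holder}), and the second is at most $R^{-\sigma} \le \tau I$.
\end{proof}

\subsection{The fine structure of $f_0$}

We shall smooth $f_0$ so that it oscillates rapidly only in the directions of $\gp_0$. Put
\[
|Z|_* = \max( R_1 \| Z_\gk \|, R_1 \| Z_\ga \|, R \| Z_0 \| ), \qquad B(j) = \exp \{ Z \in \g : |Z|_* \le j \}.
\]
We have $\exp Z \exp Z' = \exp(Z + Z' + o(1/R))$ whenever $\|Z\|, \|Z'\| \ll 1/R_1$, and we use this without comment. In particular, $B(i)B(j) \subset B(i+j+1)$ for bounded $i$ and $j$. For $j = 1, 3, 5$, let $f_j(x) \ge 0$ be the root mean square of $f_0(xg)$ over $g \in B(j)$. Let $\chi_0$ be a probability density on $B(1)$ obtained by rescaling a fixed smooth bump function in exponential co-ordinates, and put $f(x) = \int f_3(xg) \chi_0(g) dg$.

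For $g \in B(1)$ we have $f_1(x) \ll f_3(xg) \ll f_5(x)$. When $B(1)$ is rescaled to unit size, the invariant vector field defined by $Z$ has $C^1$ norm $O(|Z|_*)$, because $R \le R_1^2$. It follows that
\be
\label{fderiv}
f_1 \ll f \ll f_5, \qquad Z f \ll |Z|_* f_5, \qquad Z Z' f \ll |Z|_* |Z'|_* f_5.
\ee
By Cauchy-Schwarz, $f_1(x) f_1(y) \ge \E_{g \in B(1)} f_0(xg) f_0(yg)$. Lemma \ref{lower} and the invariance of $\omega$ then give
\be
\label{flower}
\langle \cT f, f \rangle \gg L^{-n\eta} I.
\ee

Fix a non-negative function $\chi \in C_0^\infty(\gp_0)$, supported in the unit ball, with $\| \chi \|_2 = 1$. For $y \in Y$ and $W \in \gp_0$, define
\[
V_y(W) = R_1^{m/2} \chi(R_1 W) f(y \exp W), \qquad V_y^+(W) = R_1^{m/2} \, 1_{\|W\| \le 1/R_1} \, f_5(y \exp W).
\]
Suppose that $W$ and $g$ are uniformly distributed in $\{ \|W\| \le 1/R_1 \}$ and $B(5)$. The product $\exp(W) g$ lies within $O(1/R_1)$ of the identity, and determines $W$ up to $O(1/R)$. As $B(5)$ has volume $\sim R_1^{m-d} R^{-m}$, the density of the product is $O(R_1^d)$. Hence $\| V_y^+ \|_2^2 \ll P_{R_1/C}(\nu_R w)(y)$ for a constant $C$. This is $\ll (\nu_R w)_{R_1}(y)$, and is also $\ll R^\sigma \nu_{R_1}(y)$ by Lemma \ref{kernel}(c). We conclude that
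\be
\label{Vbound}
\int_1^2 \| V^+_{xa_z} \|_2^2 dz \ll \Phi(x)^2, \qquad \sup_{1 \le z \le 2} \| V^+_{xa_z} \|_2^2 \ll R^\sigma \Phi(x)^2.
\ee

Let $\widehat{V}_y$ be the unitary Fourier transform of $V_y$ with respect to $e^{-i(\xi,W)}$. We next show that it is usually spread over many balls of radius $R_0$.

\begin{lemma}
\label{spread}
If $\Gamma(y) = \sup_{\xi'} \int_{\| \xi - \xi' \| \le R_0} |\widehat{V}_y(\xi)|^2 d\xi$, then $\int_Y \Gamma \ll \tau I$.
\end{lemma}

\begin{proof}
Let $W'$ and $W''$ range over the ball of radius $1/R_0$ in $\gp_0$. We have $\E_{W'} e^{i(\xi,W')} \ge \cos 1$ for $\| \xi \| \le R_0$. As $V_y \ge 0$, Plancherel's theorem gives
\be
\label{Gamma1}
\Gamma(y) \ll \int_{\gp_0} \big( \E_{W'} V_y(W + W') \big)^2 dW.
\ee
Let $\nu^\flat(x)$ and $w^\flat(x)$ be the averages of $\nu_R(xg)$ and $w(xg)$ over $g \in B(5)$. When $|Z|_* \le 5$, Proposition \ref{lift}(a) and the $K$-invariance of $w$ give
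\[
\nu_R(x \exp Z) \sim \nu_R(x \exp Z_\gk), \qquad w(x \exp Z) \sim w(x \exp Z_\ga).
\]
The variables $Z_\gk$ and $Z_\ga$ are independent, so $f_5^2 \sim \nu^\flat w^\flat$. Applying Cauchy-Schwarz in (\ref{Gamma1}), we obtain
\be
\label{Gamma2}
\Gamma(y) \ll \E_{\|W\| \le 2/R_1} \E_{W', W''} \, \nu^\flat(y \exp(W+W')) \, w^\flat(y \exp(W+W'')).
\ee
Put $J(g) = \int_Y \nu_R(yg) w(y) dy$. This function is invariant under $K$ on the left. It changes by a bounded factor when $g$ is multiplied on the right by a bounded element of $A$, or by an element $1 + O(1/R)$. Therefore $J(\exp Z) \sim J(\exp Z')$ whenever $\|Z\|, \|Z'\| \ll 1/R_1$ and $\| Z_0 - Z'_0 \| \ll 1/R$. Integrating (\ref{Gamma2}) over $y$ now gives
\[
\int_Y \Gamma \ll \E_{W', W''} J(\exp(W' - W'')) \ll \E_{Z \in \g, \, \|Z\| \le 3/R_0} J(\exp Z) = \int (P_{R_0/3} \nu_R) w,
\]
and this is $\ll \tau I$ by Lemma \ref{kernel}(c) and (\ref{holder}).
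\end{proof}

\subsection{Tensor powers}

Let $V(x) \in L^2([1,2] \times \gp_0)$ be the function $(z,W) \mapsto V_{xa_z}(W)$, and define
\[
\Theta(x) = \Phi(x)^{1-r} V(x)^{\otimes r} \in L^2 \big( ([1,2] \times \gp_0)^r \big).
\]
The operators $\cT$, $\cC$, and $\Pi_\cE$ act on $\Theta$ through the variable $x$. We let $\cQ$ act as the Fourier multiplier $\cQ(z,\xi)$ in the variables $W_1, \ldots, W_r$.

\begin{lemma}
\label{casimir}
We have $\| \Theta \|_2^2 \ll I$, $\| \nabla \Theta \|_2^2 \ll R^2 I$, and $\| (\cC - \cQ) \Theta \|_2^2 \ll (RR_1)^2 I$.
\end{lemma}

\begin{proof}
Put $\Theta^+ = \Phi(x)^{1-r} \prod_i V^+_{xa_{z_i}}(W_i)$, so that $\| \Theta^+ \|_2^2 \ll I$ by (\ref{Vbound}). The first two bounds follow from (\ref{fderiv}).

Let $Z$ be one of our basis vectors of $\g$. Let $\partial_Z$ be the sum over $i$ of the derivative in $W_i$ in the direction $(\Ad(a_{z_i})^{-1} Z)_0$. It commutes with $Z$, and its symbol is $\sqrt{-1} \, (\zeta, Z)$, where $\zeta = \sum \Ad(a_{z_i}) \xi_i$. Hence $\cQ = -\sum_Z (Z,Z) \partial_Z^2$, and it suffices to prove that
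\be
\label{product}
(Z + \partial_Z)(Z - \partial_Z) \Theta \ll R R_1 \Theta^+.
\ee
Each derivative that falls on $\Phi^{1-r}$ or on a cutoff $\chi(R_1 W_i)$ contributes a factor $O(R_1)$. For the other factors, we have
\[
(Z - \partial_Z) [ f(xa_z \exp W) ] = (E f)(xa_z \exp W),
\]
where $E = E(z,W) \in \g$ is smooth and $E(z,0) \in \gk + \ga$. For $\| W \| \le 1/R_1$ we thus have $|E|_* \ll R_1 + R/R_1 \ll R_1$. By (\ref{fderiv}), the expression above is $\ll R_1 f_5$, and its image under $Z + \partial_Z$ is $\ll RR_1 f_5$. As $(Z + \partial_Z) f \ll R f_5$, the product rule gives (\ref{product}).
\end{proof}

We may now prove (\ref{taubound}). The inner products $\langle V(x), V(y) \rangle$ are non-negative, and their integral against $\omega$ is $\langle \cT f, f \rangle$. We also have
\[
\langle \cT \Theta, \Theta \rangle = \iint \frac{ \langle V(x), V(y) \rangle^r }{ (\Phi(x) \Phi(y))^{r-1} } d\omega(x,y).
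\]
H\"older's inequality, (\ref{flower}), and Lemma \ref{upper} therefore give
\[
\langle \cT \Theta, \Theta \rangle \ge \frac{ \langle \cT f, f \rangle^r }{ \langle \cT \Phi, \Phi \rangle^{r-1} } \gg L^{-r(n+1)\eta} I \ge L^{-b/2} I.
\]
The inequality (\ref{spec2}) extends to functions with values in a Hilbert space by summing over co-ordinates. For $\Theta$, its first and last terms are $O(L^{-b} I)$, and so
\be
\label{large}
\| \Pi_\cE \Theta \|_2^2 \gg L^{-n-1} I.
\ee

Let $\Pi'$ be the Fourier multiplier given by the characteristic function of the set where $\dist(\cQ(z,\xi), \cE) \le R^{2-\theta/2}$. It commutes with $\cC$, and $|\cC - \cQ| \ge R^{2-\theta/2}$ on the range of $\Pi_\cE (1 - \Pi')$. Lemma \ref{casimir} then gives
\be
\label{compare}
\| \Pi_\cE \Theta \|_2^2 \le \| \Pi' \Theta \|_2^2 + O(R^{-\theta} I).
\ee

Fix $x \in Y$, and put $h_x(z,\xi) = \Phi(x)^{-2} |\widehat{V}_{xa_z}(\xi)|^2$. Then $\Phi(x)^{-2} \| \Pi' \Theta(x) \|^2$ is the integral of $\prod h_x(z_i,\xi_i)$ over the set defining $\Pi'$. By (\ref{Vbound}) we have $\iint h_x \ll 1$ and $\int h_x d\xi \ll R^\sigma$. By (\ref{fderiv}) we also have $\iint \| \xi \|^2 h_x \ll R^2$, so the region $\| \xi \| > R^{1+\sigma}$ has mass $O(R^{-2\sigma})$. We discard this region, rescale $\xi$ by $R^{1+\sigma}$ and $\cE$ by $R^{2+2\sigma}$, and divide $h_x$ by a constant. Proposition \ref{anti} then applies with $\delta = R^{-\theta/2}$, for which $\delta^{c_1} = R^{-5\sigma}$. Balls of radius $\delta^{c_1}$ correspond to balls of radius $R^{1-4\sigma} \le R_0$ before rescaling, and so
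\[
\| \Pi' \Theta(x) \|^2 \ll \Phi(x)^2 \Big( \Phi(x)^{-2} \int_1^2 \Gamma(xa_z) dz + R^{-\sigma} \Big)^{2^{-r}}.
\]
We integrate over $x$, using Jensen's inequality for the probability measure $\Phi^2 dx / I$ and Lemma \ref{spread}. This gives $\| \Pi' \Theta \|_2^2 \ll \tau^{2^{-r}} I$. Combined with (\ref{large}) and (\ref{compare}), it implies (\ref{taubound}) and completes the proof of Proposition \ref{scales}.

\section{Values of the Casimir symbol}
\label{sec6}

In this section we prove Proposition \ref{anti}. The form $(\, ,)$ is indefinite, and so is constant on many affine subspaces of $\g$. We first show that such a subspace cannot follow the moving spaces $\Ad(a_z)\gp_0$.

\begin{lemma}
\label{rigid}
There is $\ell = \ell(G)$ with the following property. Let $z_1, \ldots, z_\ell > 0$ be distinct, let $\zeta_j \in \Ad(a_{z_j}) \gp_0$, and suppose that $(\zeta_j, \zeta_{j'})$ has the same value $c$ for all $j$ and $j'$, including $j=j'$. Then all $\zeta_j$ are zero.
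\end{lemma}

\begin{proof}
Let $E$ be the span of the differences $\zeta_j - \zeta_{j'}$. It is totally isotropic, and the product of any two elements of $\zeta_1 + E$ is $c$. As the form is positive definite on $\Ad(a_z)\gp_0$, the sum $E + \Ad(a_z) \gp_0$ is direct for all $z>0$. The condition that it contain $\zeta_1$ is therefore the vanishing of certain minors, which are Laurent polynomials in $z$ of degree bounded in terms of $G$. They vanish at $z_1, \ldots, z_\ell$, and hence identically if $\ell$ is large.

For every $z>0$ there is thus a unique $\xi(z) \in \gp_0$ with $\Ad(a_z) \xi(z) \in \zeta_1 + E$. It is a rational function of $z$ by Cramer's rule, and satisfies
\[
\| \xi(z) \|^2 = c = ( \Ad(a_2) \xi(2z), \xi(z) ).
\]
Being rational and bounded, it has a limit $\xi$ as $z \to \infty$, and $(\Ad(a_2)\xi, \xi) = \| \xi \|^2 = c$. Write $\xi = \sum_{\alpha>0} (X_\alpha + X_\alpha^*)$, with $X_\alpha$ in the root space of $\alpha$. Then
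\[
0 = (\Ad(a_2)\xi, \xi) - \| \xi \|^2 = \sum_{\alpha>0} \big( 2^{\alpha(H_0)} + 2^{-\alpha(H_0)} - 2 \big) \| X_\alpha \|^2.
\]
As no root vanishes on $H_0$, we have $\xi = 0$. Hence $c=0$, and $\zeta_j = 0$ by positivity.
\end{proof}

We shall apply this to arrays $(z_{ij}, \xi_{ij})$ with $1 \le i \le r$ and $1 \le j \le \ell$, where $z_{ij} \in [1,2]$, $\xi_{ij} \in \gp_0$, and $\| \xi_{ij} \| \le 2$. Put $\zeta_{ij} = \Ad(a_{z_{ij}}) \xi_{ij}$. Let $F_1$ be the least of the numbers $\| \xi_{ij} \|$ and $|z_{ij} - z_{ij'}|$ with $j \ne j'$, and let
\[
F_2 = \max_{i \ne i'} \max_{j, j'} | (\zeta_{ij}, \zeta_{i'j'}) - (\zeta_{i1}, \zeta_{i'1}) |.
\]

\begin{lemma}
\label{loj}
There is $N = N(G)$ such that $F_1^N \ll F_2$ for all arrays.
\end{lemma}

\begin{proof}
The functions $F_1$ and $F_2$ are continuous and semialgebraic on a compact semialgebraic set. By \L ojasiewicz's inequality \cite[Corollary 2.6.7]{BCR}, it suffices to show that $F_2 = 0$ implies $F_1 = 0$. Let $E_i$ be the span of $\zeta_{i1}, \ldots, \zeta_{i\ell}$. If $F_2 = 0$, the differences $\zeta_{ij} - \zeta_{ij'}$ are orthogonal to $E_{i'}$ for all $i' \ne i$. As $r > \dim \g$, there is an $i$ with $E_i \subseteq E_1 + \cdots + E_{i-1}$. For this $i$ the differences are orthogonal to $E_i$ itself, so all the products $(\zeta_{ij}, \zeta_{ij'})$ are equal. Lemma \ref{rigid} now gives $F_1 = 0$.
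\end{proof}

\begin{proof}[Proof of Proposition \ref{anti}]
We shall twice use the following consequence of H\"older's inequality, applied in one variable at a time. Let $S$ be a set of measure $P$ in a product of $r$ spaces of measure at most 1, and choose $l$ points in each factor. Then the choices for which all $l^r$ resulting tuples lie in $S$ have measure at least $P^{l^r}$.

Let $P$ be the integral to be estimated, and suppose that $P^{2^r} > r\gamma + \delta^{c_1}$. Write $h(z,\xi) = h_0(z) h_z(\xi)$, where each $h_z$ is a probability density, and give the set of triples $(z,\xi,\xi')$ the measure with density $h_0(z) h_z(\xi) h_z(\xi')$. It has total mass at most 1, and the triples with $\| \xi - \xi' \| \le \delta^{c_1}$ have mass at most $\gamma$.

We apply the fact above with $l=2$ for fixed $z_1, \ldots, z_r$, and then integrate over the $z_i$ using H\"older's inequality. This gives a set of $r$-tuples of triples, of measure at least $P^{2^r}$, on which $\cQ$ lies within $\delta$ of $\cE$ for all $2^r$ choices between $\xi_i$ and $\xi_i'$. A subset of measure at least $\delta^{c_1}$ also has $\| \xi_i - \xi_i' \| > \delta^{c_1}$ for all $i$. Put $\zeta_i = \Ad(a_{z_i})(\xi_i - \xi_i')$. For $i \ne i'$, the number $2(\zeta_i, \zeta_{i'})$ is a second difference of $\cQ$, and so lies within $4\delta$ of the set $\cE + \cE - \cE - \cE$. By the pigeonhole principle there is a further subset $S$, of measure at least $\delta^{c_1(1+2r^2)}$, on which each of these products $(\zeta_i, \zeta_{i'})$ varies by at most $4\delta$.

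We next apply the fact to $S$ with $l = \ell$. If $c' = c_1 (1+2r^2) \ell^r$, it gives a set of measure at least $\delta^{c'}$ consisting of $r \times \ell$ arrays of triples, such that every choice of one entry from each row lies in $S$. As $h_0 \le \delta^{-c_1}$, the arrays in which two values of $z$ in the same row are within $\delta^{3c'}$ of each other have measure $O(\delta^{2c'})$, so our set contains an array for which this does not happen. Replacing each of its entries $(z,\xi,\xi')$ by $(z, \xi - \xi')$, we obtain an array with $F_1 \ge \delta^{3c'}$ and $F_2 \le 4\delta$. If $c_1$ is chosen so that $3c'N \le 1/2$, this contradicts Lemma \ref{loj} for small $\delta$.
\end{proof}

\section{Hecke eigenvalues of typical forms}
\label{sec7}

Theorem \ref{main}(ii) follows from Theorem \ref{criterion} and the next proposition.

\begin{prop}
Let $L = (\log t)^{5/\eta}$. There is $c>0$ such that (\ref{thick}) fails for at most $O(t^{\dim X - c})$ members of any orthonormal set of Hecke-Maass forms with spectral parameters in $tB^*$.
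\end{prop}

\begin{proof}
We regard Hecke operators as functions on $\bG(\A_f)$, giving $K_f$ volume 1. The value of $T_v T_v^*$ at the identity is $m_v = 1 + q_v^{-1} + \cdots + q_v^{1-n}$. Put
\[
U = \sum_{q_v \le L} (T_v T_v^* - m_v),
\]
and let $N \sim L/\log L$ be the number of terms. A form that fails (\ref{thick}) has $U$-eigenvalue at most $-N/2$. Evaluation at the identity is integration against the product of the local Plancherel measures, under which the terms of $U$ are independent, have mean zero, and are bounded by $n^2$. The usual moment bound for such sums gives $U^{2j}(1) \le (CjN)^j$ for all $j \ge 1$.

Let $P = P_{C't}$, where the constant $C'$ is so large that $P$ has eigenvalue at least $1/2$ on our forms. On $L^2(X)$, the operator $P^2$ is given by a kernel $k_t \ll t^{\dim X}$ that is supported within $O(1/t)$ of the image of $K$. If $\mathcal N$ is the number of forms to be bounded, taking the trace of the positive semidefinite operator $U^{2j} P^2$ gives
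\[
\mathcal N (N/2)^{2j} \ll \int_\Omega \sum_{\gamma \in \bG(F)} |U^{2j}(x_f^{-1} \gamma x_f)| \, k_t(x_\infty^{-1} \gamma x_\infty) dx,
\]
where $\Omega \subset \bG(\A)$ is a fixed compact set. The identity contributes $O(t^{\dim X} (CjN)^j)$.

Suppose that $\gamma \ne 1$ contributes at a point $x$. Then $\gamma$ is bounded at infinity, and conjugation by $\gamma$ acts on a fixed order of $D$ with denominator at most $L^{O(j)}$. For some $y$ in a fixed basis of this order, the element $\gamma y \gamma^{-1} - y$ is nonzero. Its norm to $\Q$ is then at least $L^{-O(j)}$ in absolute value, and as it is bounded in $D_\infty$, each of its archimedean components has size at least $L^{-O(j)}$. Write $x_\infty^{-1} \gamma x_\infty = k(1 + O(1/t))$ with $k$ in the image of $K$. As $\gp$ generates the noncompact factors of $\g$, the map $\Ad(k) - 1$ has norm at least $L^{-O(j)}$ on $\gp$, provided that $L^j$ is at most a small power of $t$. If $\gamma$ also contributes at a point of $x_\infty \exp(W) K$ with $W \in \gp$ bounded, then $\Ad(k)W - W \ll 1/t$. The set on which $\gamma$ contributes therefore has measure at most $L^{O(j)}/t$. As $U^{2j}$ has $L^1$ norm $L^{O(j)}$, the terms with $\gamma \ne 1$ contribute $t^{\dim X - 1} L^{O(j)}$ in total.

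We take $j = \lfloor c' \log t / \log L \rfloor$ with $c'>0$ small, so that the bound for the identity dominates. Since $j \le \log t \le L^{1/5}$, we obtain
\[
\mathcal N \ll t^{\dim X} (4Cj/N)^j \le t^{\dim X} L^{-j/2} \ll t^{\dim X - c'/3}. \qedhere
\]
\end{proof}

\end{document}
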